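\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Sp}{\mathbb S^{n-1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Rigidity in fixed angle scattering]{Rigidity of the homogeneous medium in fixed angle scattering: the optimal number of plane waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In fixed angle scattering a medium is probed by a few plane waves, and the field is recorded outside over a range of frequencies. The rigidity problem asks whether a medium that scatters none of these waves must be the homogeneous medium written in other coordinates. We solve this problem for anisotropic acoustic media with bounded measurable coefficients in $\R^n$, $n\geq2$, by giving a necessary and sufficient condition on the set of directions. The least number of directions is $n(n-1)/2+1$. For Riemannian metrics it is $n$ when $n\geq3$, whereas the previous result used $n(n+1)/2$ directions and smooth metrics. We also deduce a discreteness theorem for non-scattering wave numbers that needs no sign condition on the contrast.
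\end{abstract}

\maketitle

\section{Introduction}

In a fixed angle scattering experiment, a plane wave of prescribed direction is sent towards an unknown medium and the outgoing field is recorded. Only a few directions are used, so the data depend on no more variables than the medium itself. In an anisotropic fluid the pressure obeys
\begin{equation}\label{wave}
\rho(x)\partial_t^2U-\dv(a(x)\nabla U)=0\quad\text{in }\R\times\R^n,
\end{equation}
where the matrix $a$ is the inverse of the mass density and $\rho$ is the compressibility. A variable sound speed $c$ corresponds to $a=I$, $\rho=c^{-2}$. A Riemannian metric $g$ corresponds to
\begin{equation}\label{metric}
a=\sqrt{\det g}\;g^{-1},\qquad \rho=\sqrt{\det g}.
\end{equation}
If the homogeneous medium is written in new coordinates that agree with the old ones outside a ball, the resulting coefficients scatter no wave at all. Acoustic cloaks are designed on this principle (see e.g. \cite{CS,GKLU}). The rigidity problem asks for the converse: which sets of plane waves are able to detect every other medium?

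For a potential added to the Laplacian, fixed angle data were studied in \cite{BLM,St}, and Rakesh and Salo \cite{RS} proved uniqueness from two opposite directions. Less is known when the unknown is the principal part of the equation. With complete boundary data, a smooth metric is determined up to a change of coordinates by the boundary control method \cite{BK}. That method rests on unique continuation \cite{Ta} and needs some regularity of the coefficients (see \cite{AKKLT}). Bounded measurable anisotropic conductivities were treated in the plane in \cite{ALP}. With finitely many plane waves, the closest work is that of Oksanen, Rakesh and Salo \cite{ORS1,ORS2}. They proved rigidity for smooth sound speeds with one direction and for smooth Riemannian metrics with $n(n+1)/2$ directions, and they also treated Lorentzian metrics.

To our knowledge two questions remained open. The first is how many directions are really needed for anisotropic media, and which ones. The second is whether rigidity holds for bounded measurable anisotropic coefficients in dimension $n\geq3$, where unique continuation fails \cite{Fi,Mi}. The second question seems to have been open even with all directions available. We answer both, by means of the low frequency method that Kian and Uhlmann \cite{KU} developed for photoacoustic tomography.

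\section{Statement of the results}

Let $n\geq2$, and let $B\subset\R^n$ be an open ball with outward unit normal $\nu$. By a \emph{medium} we mean a pair $(a,\rho)$ of bounded measurable functions on $\R^n$, with $a$ real symmetric matrix valued and $\rho$ real valued, such that for some $b>0$
\begin{equation}\label{ell}
a\geq bI,\quad\rho\geq b\quad\text{in }\R^n,\qquad a=I,\quad\rho=1\quad\text{in }\R^n\setminus B.
\end{equation}
We put $\A v=-\dv(a\nabla v)$ and consider, in the weak sense, the equation
\begin{equation}\label{eq}
\A u+p^2\rho u=0\quad\text{in }\R^n,\qquad p\in\C.
\end{equation}
Time harmonic waves of wave number $k>0$ correspond to $p=ik$.

\begin{Def}\label{d1}
For $\omega\in\Sp$, let $Z(\omega)$ be the set of $p\in\C$ for which \eqref{eq} has a solution $u\in H^1_{loc}(\R^n)$ with $u=e^{p\,\omega\cdot x}$ in $\R^n\setminus B$. The medium is \emph{invisible in the direction $\omega$} if $Z(\omega)$ has an accumulation point in $\C$.
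\end{Def}

This holds if the plane wave of direction $\omega$ produces no far field in some band of frequencies. It is even enough that its forward scattering amplitude vanishes in the band, or that one plane pulse crosses the medium unchanged (see Section \ref{s7}).

For a map $X=(X_1,\dots,X_n)$ we denote by $DX$ the matrix with rows $\nabla X_j$.

\begin{Def}\label{d2}
The medium is \emph{trivial} if there is a bi-Lipschitz homeomorphism $X$ of $\R^n$, equal to the identity outside $B$, such that
\begin{equation}\label{triv}
\det DX=\rho,\qquad DX\,a\,DX^T=\rho I\quad\text{a.e.}
\end{equation}
\end{Def}

For a trivial medium, the change of variables $y=X(x)$ turns \eqref{eq} into $-\Delta u+p^2u=0$. Hence $\A X_j=0$ for every $j$, the functions $e^{p\,\omega\cdot X}$ solve \eqref{eq}, and the medium is invisible in all directions.

Given a non-empty set $\Theta\subset\Sp$, let $V_\Theta$ be the space of real symmetric matrices $T$ such that $\omega\mapsto T\omega\cdot\omega$ is constant on $\Theta$. We shall use the condition
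\begin{equation}\label{R}
\exists\,\xi\in\R^n\ \text{ such that }\quad (T\in V_\Theta\ \text{ and }\ T\xi=0)\ \Rightarrow\ T=0.
\end{equation}
The main theorem says that this condition characterizes rigidity.

\begin{Thm}\label{t1}
Let $\Theta\subset\Sp$ be non-empty. If \eqref{R} holds, every medium that is invisible in all directions of $\Theta$ is trivial. If \eqref{R} fails, there are non-trivial media with $C^\infty$ coefficients, arbitrarily close to $(I,1)$, that are invisible in all directions of $\Theta$.
\end{Thm}

Condition \eqref{R} is easy to check, and it gives the exact number of waves required.

\begin{cor}\label{c1}
The least cardinality of a set $\Theta$ satisfying \eqref{R} is $n(n-1)/2+1$. For $n=2$, \eqref{R} holds if and only if $\Theta$ contains two non-parallel directions. For $n=3$, it holds if and only if $\Theta$ contains four pairwise non-parallel directions that do not all lie in one plane.
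\end{cor}

Fewer waves suffice for Riemannian metrics. For the medium \eqref{metric}, condition \eqref{triv} means that $g=DX^TDX$, that is, $g$ is the pull-back of the Euclidean metric by $X$.

\begin{Thm}\label{t2}
Let $g$ be a bounded, measurable, uniformly positive definite metric on $\R^n$ that is Euclidean outside $B$. Assume that the medium \eqref{metric} is invisible in all directions of $\The\!ta$, where one of the following holds:
\begin{itemize}
\item[(a)] $\Theta$ contains an orthonormal basis of $\R^n$;
\item[(b)] $n=3$ and $\Theta$ contains a basis of $\R^3$;
\item[(c)] $n=2$ and $\Theta\neq\emptyset$.
\end{itemize}
Then the medium is trivial. On the other hand, if $n\geq3$ and $\Theta$ has at most $n-1$ elements, there is a $C^\infty$ metric whose medium is non-trivial and invisible in all directions of $\Theta$.
\end{Thm}

For isotropic media no change of coordinates is left.

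\begin{cor}\label{c2}
If $a=I$ and the medium is invisible in one direction, then $\rho=1$. If $a=\sigma I$ with $\sigma$ scalar, and the medium is invisible in all directions of a set satisfying \eqref{R}, then $\sigma=\rho=1$.
\end{cor}

These results all come from the following description of invisibility in one direction.

\begin{prop}\label{p1}
For a medium $(a,\rho)$ and $\omega\in\Sp$, the following are equivalent:
\begin{itemize}
\item[(i)] the medium is invisible in the direction $\omega$;
\item[(ii)] $Z(\omega)=\C$;
\item[(iii)] there is a real Lipschitz function $h$ on $\R^n$, equal to $\omega\cdot x$ outside $B$, such that
\begin{equation}\label{eik}
\A h=0\ \text{ in }\R^n,\qquad a\nabla h\cdot\nabla h=\rho\ \text{ a.e.}
\end{equation}
\end{itemize}
\end{prop}

Let us compare these statements with \cite{ORS1}. Theorem \ref{t2} lowers the number of plane waves from $n(n+1)/2$ to $n$, which in $\R^3$ means from six to three. It shows that no further reduction is possible for $n\geq3$, and it removes all smoothness assumptions. Theorem \ref{t1} concerns the larger class in which $a$ and $\rho$ are independent. There the optimal number is that of the unknown functions, $n(n+1)/2+1$, less the $n$ functions in a change of coordinates. For metrics the same count gives $n(n-1)/2$, so for $n\geq4$ rigidity holds with fewer waves than there are unknown functions. For rays the situation is different, since Bialy \cite{Bi} constructed smooth non-flat metrics whose geodesics emerge undeflected in $n(n+1)/2$ directions.

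In one respect \cite{ORS1} asks for less. It uses observations on a finite time interval, while we need a band of frequencies or, in the time domain, all times. We also stress that our theorems compare an arbitrary medium with the homogeneous one. We do not prove uniqueness for two arbitrary media.

The method is taken from \cite{KU}. There the Laplace transform of a wave is expanded to all orders at $p=0$, and its coefficients are found to satisfy $\A u^{(k)}=-c^{-2}u^{(k-2)}$. These equations are then tested against a coefficient that is $\A$-harmonic. The resulting integral has a sign because the sound speeds are assumed to be ordered. Our new step is to test the same equations against the square and the cube of the harmonic coefficient as well. At order four the terms combine into a perfect square, for every medium (Lemma \ref{l2}). No ordering, regularity or unique continuation is then needed. The low frequency sum rules of \cite{Pu,SGK} concern the coefficient of order two and rely on a causality assumption, which we do not make.

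Some other ideas also have precedents. In the smooth case, harmonic solutions of the eikonal equation are obtained and used as coordinates in \cite{ORS1}, by means of geometrical optics and unique continuation. That a conductivity becomes divergence free in harmonic coordinates is familiar in homogenization (see e.g. \cite{OZ}). The proof of Theorem \ref{t2} ends with a volume comparison in the spirit of \cite{BI}.

The remaining sections proceed in this order. Section \ref{s3} contains the low frequency expansion and the identity of order four, from which Proposition \ref{p1} is derived in Section \ref{s4}. Theorem \ref{t1} is proved in Section \ref{s5}, and Theorem \ref{t2} and the two corollaries in Section \ref{s6}. Section \ref{s7} relates the results to non-scattering wave numbers. The appendix shows that the harmonic coordinates of Section \ref{s5} define a bi-Lipschitz homeomorphism.

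\section{Preliminary properties of solutions of \eqref{eq} at low frequency}\label{s3}

In this section the medium is arbitrary. We fix $\omega\in\Sp$ and write $\ell(x)=\omega\cdot x$. Let $0<\lambda_1\leq\lambda_2\leq\cdots$ be the Dirichlet eigenvalues of $\rho^{-1}\A$ in $B$, and let $P=\{\pm i\sqrt{\lambda_j}:j\geq1\}$. This is a closed discrete subset of $\C$.

\begin{lem}\label{l1}
For $p\in\C\setminus P$ there is a unique $u(p)\in H^1(B)$ such that
\begin{equation}\label{dir}
\A u(p)+p^2\rho u(p)=0\ \text{ in }B,\qquad u(p)-e^{p\ell}\in H^1_0(B).
\end{equation}
The map $p\mapsto u(p)$ is meromorphic in $\C$, and for $|p|<\sqrt{\lambda_1}$ we have $u(p)=\sum_{k\geq0}u^{(k)}p^k$ in $H^1(B)$. The coefficients are real valued, $u^{(k)}-\ell^k/k!\in H^1_0(B)$, and
\begin{equation}\label{rec}
u^{(0)}=1,\qquad \A u^{(1)}=0,\qquad \A u^{(k)}=-\rho u^{(k-2)},\quad k\geq2,\qquad\text{in }B.
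\end{equation}
Moreover $u^{(1)}\in L^\infty(B)$.
\end{lem}

\begin{proof}
The operators $\A+p^2\rho:H^1_0(B)\to H^{-1}(B)$ form a holomorphic Fredholm family, invertible exactly for $p\notin P$. By the analytic Fredholm theorem the inverse $R(p)$ is meromorphic in $\C$. The unique solution of \eqref{dir} is
$$u(p)=e^{p\ell}-R(p)(\A+p^2\rho)e^{p\ell}.$$
It is holomorphic for $|p|<\sqrt{\lambda_1}$ and real valued for real $p$, and $u(0)=1$. Comparing powers of $p$ in \eqref{dir} gives the boundary values and \eqref{rec}. Finally, $u^{(1)}$ is bounded by the weak maximum principle \cite[Theorem 8.1]{GT}.
\end{proof}

For $v\in H^1(B)$ we define the conormal derivative of $u(p)$, tested against $v$, by
$$N(p,v)=\int_B\big(a\nabla u(p)\cdot\nabla v+p^2\rho\,u(p)v\big)dx.$$
Near $p=0$ we have $N(p,v)=\sum_{k\geq1}N_k(v)p^k$, where, with $u^{(-1)}=0$,
$$N_k(v)=\int_B\big(a\nabla u^{(k)}\cdot\nabla v+\rho\,u^{(k-2)}v\big)dx.$$
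By \eqref{rec}, $N_k$ vanishes on $H^1_0(B)$. Thus \emph{$N_k(v)$ depends only on the trace of $v$ on $\partial B$}. We now consider the scalar function
$$m(p)=N(p,e^{-p\ell}).$$

\begin{lem}\label{l2}
Let $h=u^{(1)}$ and $w=u^{(2)}-h^2/2$. Then $w\in H^1_0(B)$,
\begin{equation}\label{Aw}
\A w=a\nabla h\cdot\nabla h-\rho\quad\text{in }B,
\end{equation}
and the coefficient $m_4$ of $p^4$ in the Taylor series of $m$ at $0$ is
\begin{equation}\label{key}
m_4=-\int_Ba\nabla w\cdot\nabla w\,dx.
\end{equation}
\end{lem}

\begin{proof}
Since $h\in H^1(B)\cap L^\infty(B)$, the functions $h^2$ and $h^3$ belong to $H^1(B)$ and have the same traces as $\ell^2$ and $\ell^3$. Hence $w\in H^1_0(B)$. Put $q=h^2/2$ and $U=u^{(2)}$, and write
$$[f_1,f_2]=\int_Ba\nabla f_1\cdot\nabla f_2\,dx,\qquad (f_1,f_2)=\int_B\rho f_1f_2\,dx.$$
For $\varphi\in C^\infty_0(B)$ we have $[h,h\varphi]=0$, and therefore
$$[q,\varphi]=-\int_B\varphi\,a\nabla h\cdot\nabla h\,dx.$$
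Together with $\A U=-\rho$, this gives \eqref{Aw}.

Expanding $e^{-p\ell}$ in powers of $p$, we find
\begin{equation}\label{m4}
m_4=-\tfrac16N_1(\ell^3)+N_2(\ell^2/2)-N_3(\ell)+N_4(1).
\end{equation}
In each term we may replace the test function by another one with the same trace. Replacing $\ell^3$ by $h^3$ gives
$$N_1(\ell^3)=[h,h^3]=3\int_Bh^2\,a\nabla h\cdot\nabla h\,dx=3[q,q].$$
The function $2q-U$ has the trace of $\ell^2/2$, so
$$N_2(\ell^2/2)=N_2(2q-U)=2[U,q]-[U,U]+(h,h)-(1,U).$$
Since $[u^{(3)},h]=N_1(u^{(3)})=\frac16N_1(\ell^3)=\frac12[q,q]$, we get
$$N_3(\ell)=N_3(h)=[u^{(3)},h]+(h,h)=\tfrac12[q,q]+(h,h).$$
Lastly, $N_4(1)=(U,1)$. When these four values are inserted in \eqref{m4}, the terms $(h,h)$ and $(1,U)$ cancel, and we are left with
$$m_4=-[q,q]+2[U,q]-[U,U]=-[w,w].\qedhere$$
\end{proof}

We shall also use the following chain rule. Let $Y=(Y_1,\dots,Y_d)$ be a real Lipschitz map with $\A Y_j=0$ in an open set, and let $\Phi$ be smooth near its range. Then, in that open set,
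\begin{equation}\label{chain}
\A(\Phi\circ Y)=-\sum_{i,j=1}^d(\partial_i\partial_j\Phi)(Y)\;a\nabla Y_i\cdot\nabla Y_j.
\end{equation}
To see this, take a test function $\varphi$, test $\A Y_i=0$ against $(\partial_i\Phi)(Y)\varphi$, and sum over $i$.

\section{Proof of Proposition \ref{p1}}\label{s4}

Clearly (ii) implies (i). If (iii) holds, \eqref{chain} gives $\A e^{ph}=-p^2\rho e^{ph}$ in $\R^n$ for every $p\in\C$. Since $e^{ph}=e^{p\ell}$ outside $B$, we obtain (ii).

Assume now (i), and let $p\in Z(\omega)\setminus P$. The solution in Definition \ref{d1} coincides with $u(p)$ in $B$. Testing \eqref{eq} against $v\in C^\infty_0(\R^n)$ and integrating by parts outside $B$, we get
\begin{equation}\label{neu}
N(p,v)=p\int_{\partial B}e^{p\ell}\,v\;\omega\cdot\nu\,dS.
\end{equation}
By density this holds for all $v\in H^1(B)$. For fixed $v$, both sides are meromorphic functions of $p\in\C$. The set $Z(\omega)\setminus P$ has an accumulation point in $\C$, because $P$ is closed and discrete. Hence \eqref{neu} holds for all $p\in\C\setminus P$ and all $v\in H^1(B)$.

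Taking $v=e^{-p\ell}$, we find
$$m(p)=p\int_{\partial B}\omega\cdot\nu\,dS=0.$$
In particular $m_4=0$, and \eqref{key} yields $w=0$. By \eqref{Aw}, the function $h=u^{(1)}$ satisfies $a\nabla h\cdot\nabla h=\rho$ a.e. in $B$. We extend $h$ by $\ell$ outside $B$. Then $h\in H^1_{loc}(\R^n)$, and its gradient is bounded by \eqref{ell}, so $h$ is Lipschitz.

Finally, the coefficient of $p$ in \eqref{neu} gives
\begin{equation}\label{green}
\int_Ba\nabla h\cdot\nabla v\,dx=\int_{\partial B}v\;\omega\cdot\nu\,dS=\int_B\omega\cdot\nabla v\,dx,\qquad v\in H^1(B).
\end{equation}
For a function $h$ equal to $\ell$ outside $B$, this identity is equivalent to $\A h=0$ in $\R^n$. Thus (iii) holds. \qed

\section{Proof of Theorem \ref{t1}}\label{s5}

We introduce the harmonic coordinates $X=(X_1,\dots,X_n)$ of the medium. Here $X_j=x_j$ outside $B$, while $\A X_j=0$ in $B$ and $X_j-x_j\in H^1_0(B)$. We also set
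$$G=DX\,a\,DX^T,\qquad\text{that is,}\qquad G_{ij}=a\nabla X_i\cdot\nabla X_j.$$
By uniqueness for the Dirichlet problem, the function $h$ in Proposition \ref{p1} can only be $\omega\cdot X$. For the same reason, the map in Definition \ref{d2} can only be this $X$.

\begin{lem}\label{l3}
Assume that $\Theta$ spans $\R^n$ and that the medium is invisible in all directions of $\Theta$. Then $X$ is Lipschitz, $\A X_j=0$ in $\R^n$ for all $j$, and
\begin{gather}
G\omega\cdot\omega=\rho\quad\text{a.e.},\qquad\omega\in\Theta,\label{Gom}\\
\int_Ba\nabla X_j\cdot\nabla v\,dx=\int_B\partial_jv\,dx,\qquad v\in H^1(B),\quad j=1,\dots,n.\label{greenX}
\end{gather}
\end{lem}

\begin{proof}
For $\omega\in\Theta$, the function $h=\omega\cdot X$ is Lipschitz and satisfies \eqref{eik} and \eqref{green}. The second equation in \eqref{eik} is \eqref{Gom}. The other properties are linear in $\omega$, so they extend from $\Theta$ to $\R^n$.
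\end{proof}

For $\xi\in\R^n$, let $L_\xi:V_\Theta\to\R^n$ be the map $T\mapsto T\xi$. In a fixed basis of $V_\Theta$, its matrix depends linearly on $\xi$. Condition \eqref{R} says that $L_\xi$ is injective for some $\xi$. We treat the two statements of the theorem in turn.

\medskip
\textbf{Case 1: \eqref{R} holds.} Some maximal minor of $L_\xi$ is then a non-zero polynomial. So $L_\xi$ is injective for all $\xi$ in a dense open set $\mathcal O\subset\R^n$.

We first check that $\Theta$ spans $\R^n$. Otherwise $\Theta$ lies in a hyperplane $H$, and we can choose $\xi\in\mathcal O\setminus H$. Let $\Pi$ be the projection onto $H$ along $\xi$. The matrix $T=\Pi^T\Pi$ satisfies $T\omega\cdot\omega=1$ on $\Theta$ and $T\xi=0$, which contradicts $\xi\in\mathcal O$.

Let the medium be invisible in all directions of $\Theta$, so that Lemma \ref{l3} applies. For $\xi\in\R^n$ we define
$$\begin{aligned}
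\tau(\xi)&=\int_Be^{-i\xi\cdot X(x)}G(x)\,dx-\Big(\int_Be^{-i\xi\cdot x}dx\Big)I,\\
s(\xi)&=\int_Be^{-i\xi\cdot X(x)}\rho(x)\,dx-\int_Be^{-i\xi\cdot x}dx.
\end{aligned}$$
By \eqref{Gom}, $\tau(\xi)\omega\cdot\omega=s(\xi)$ for all $\omega\in\Theta$. Hence the real and imaginary parts of $\tau(\xi)$ belong to $V_\Theta$.

Next we apply \eqref{greenX} to $v=e^{-i\xi\cdot X}$, which has the same trace as $e^{-i\xi\cdot x}$. This gives
$$\int_Be^{-i\xi\cdot X}(G\xi)_j\,dx=\xi_j\int_Be^{-i\xi\cdot x}dx,\qquad j=1,\dots,n,$$
that is, $\tau(\xi)\xi=0$. Therefore $\tau$ vanishes on $\mathcal O$, and by continuity on $\R^n$. It follows that $s$ vanishes as well.

The functions $s$ and $\tau$ are Fourier transforms of finite measures, and these measures must be zero. Outside $B$ we have $X(x)=x$, $\rho=1$ and $G=I$. Consequently, for every bounded Borel set $E\subset\R^n$,
\begin{equation}\label{push}
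\int_{X^{-1}(E)}\rho\,dx=|E|,\qquad\int_{X^{-1}(E)}G\,dx=|E|\,I.
\end{equation}
By the first identity and Theorem \ref{tA} of the appendix, $X$ is a bi-Lipschitz homeomorphism with $\det DX=\rho$. Taking $E=X(F)$ in \eqref{push}, we find $\int_FG\,dx=\int_F\rho I\,dx$ for every bounded Borel set $F$. Thus $G=\rho I$ a.e., and the medium is trivial.

\medskip
\textbf{Case 2: \eqref{R} fails.} Then $L_\xi$ has rank less than $\dim V_\Theta$ for every $\xi$. The same is true of its rank over the field of rational functions of $\xi$. After clearing denominators, we obtain a non-zero polynomial map $T:\R^n\to V_\Theta$ with $T(\xi)\xi=0$ for all $\xi$.

Let $\varphi\in C^\infty_0(B)$ be real and non-zero, and put $M=T(\partial)\varphi$. This matrix field is smooth, has compact support in $B$ and takes its values in $V_\Theta$. Its columns are divergence free, and its Fourier transform shows that $M\neq0$. We fix $\omega_0\in\Theta$ and, for small $\varepsilon>0$, define the medium
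$$a=I+\varepsilon M,\qquad\rho=a\omega_0\cdot\omega_0.$$
Then $\A x_j=0$ in $\R^n$ for all $j$, and $a\omega\cdot\omega=\rho$ for all $\omega\in\Theta$. So $h=\omega\cdot x$ satisfies \eqref{eik}, and the medium is invisible in all directions of $\Theta$.

The harmonic coordinates of this medium are $X(x)=x$. If it were trivial, \eqref{triv} would give $\rho=1$ and $a=I$, contrary to $M\neq0$. \qed

\section{Proof of Theorem \ref{t2}, Corollary \ref{c1} and Corollary \ref{c2}}\label{s6}

\textbf{Proof of Theorem \ref{t2}.} For the medium \eqref{metric} we have $\det a=\rho^{n-2}$.

We begin by reducing (c) to (a). Let $n=2$, let $\omega\in\Theta$, and let $h$ be given by Proposition \ref{p1}. Let $Q$ be the rotation by $\pi/2$. The bounded field $a\nabla h$ is divergence free in $\R^2$, so $Qa\nabla h=\nabla h^*$ for some Lipschitz function $h^*$. The exterior of $B$ is connected, and after adding a constant we have $h^*=Q\omega\cdot x$ there. As $a$ is symmetric with $\det a=1$, we have $aQa=Q$, and so $a\nabla h^*=Q\nabla h$. Hence $\A h^*=0$ and
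$$a\nabla h^*\cdot\nabla h^*=Q\nabla h\cdot Qa\nabla h=\rho.$$
The medium is therefore invisible in the direction $Q\omega$ too, and (a) holds.

Assume now (a) or (b). Then Lemma \ref{l3} applies. Put $\Gamma=G/\rho$ and $J=\det DX$. The matrix $\Gamma$ is positive semidefinite, and
$$\Gamma\omega\cdot\omega=1,\quad\omega\in\Theta,\qquad |J|=\rho\sqrt{\det\Gamma}.$$
Taking $v=X_i$ in \eqref{greenX} gives $\int_B\rho\,\Gamma\,dx=|B|I$. Evaluating this quadratic form at some $\omega\in\Theta$, and also taking its trace, we obtain
\begin{equation}\label{vol}
\int_B\rho\,dx=|B|,\qquad\int_B\rho\,\tr(\Gamma-I)\,dx=0.
\end{equation}
We claim that, almost everywhere,
\begin{equation}\label{det}
\sqrt{\det\Gamma}\leq1+\tfrac12\tr(\Gamma-I),\quad\text{with equality only if }\Gamma=I.
\end{equation}

In case (a) we have $\tr\Gamma=n$, and \eqref{det} is the inequality of arithmetic and geometric means.

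In case (b), let $0\leq\gamma_1\leq\gamma_2\leq\gamma_3$ be the eigenvalues of $\Gamma$. Since $\Gamma\omega\cdot\omega=1$ for a unit vector $\omega$, we have $(1-\gamma_1)(\gamma_3-1)\geq0$. Therefore
$$2\sqrt{\gamma_1\gamma_2\gamma_3}\leq\gamma_2+\gamma_1\gamma_3\leq\gamma_1+\gamma_2+\gamma_3-1,$$
which is the inequality in \eqref{det}. Equality forces $\gamma_1=1$ or $\gamma_3=1$, so that $\Gamma-I$ is semidefinite. Its quadratic form vanishes on the vectors of a basis, and hence $\Gamma=I$. This proves the claim.

The map $X$ is Lipschitz and equal to the identity outside $B$, so $\int_BJ\,dx=|B|$. By \eqref{det} and \eqref{vol},
$$|B|=\int_BJ\,dx\leq\int_B\rho\sqrt{\det\Gamma}\,dx\leq\int_B\rho\Big(1+\tfrac12\tr(\Gamma-I)\Big)dx=|B|.$$
Thus equality holds in \eqref{det} a.e., and $G=\rho I$. Now $h=\omega\cdot X$ satisfies \eqref{eik} for every $\omega\in\Sp$, so the medium is invisible in all directions. The set $\Sp$ satisfies \eqref{R}, because $V_{\Sp}=\R I$. By Theorem \ref{t1} the medium is trivial.

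It remains to construct the examples. Let $n\geq3$ and $\#\Theta\leq n-1$. After a rotation, $\Theta\subset\R^{n-1}\times\{0\}$. The symmetric matrices of size $n-1$ form a space of dimension $n(n-1)/2>n-1$. So there is such a matrix $S\neq0$ with $S\omega\cdot\omega=0$ for all $\omega\in\Theta$. For a real non-zero $\varphi\in C^\infty_0(B)$ and small $\varepsilon>0$, we set
$$a_{ij}=\delta_{ij}+\varepsilon S_{ij}\partial_n\varphi,\qquad a_{in}=a_{ni}=-\varepsilon\sum_{l<n}S_{il}\partial_l\varphi,\qquad i,j<n,$$
and we determine $a_{nn}$ by the condition $\det a=1$. The matrix $a$ is smooth, positive definite and equal to $I$ outside $B$. The metric $g=a^{-1}$ corresponds to the medium $(a,1)$.

By construction $\A x_i=0$ for $i<n$, and $a\omega\cdot\omega=1$ for $\omega\in\Theta$. So the medium is invisible in all directions of $\Theta$. Its harmonic coordinates satisfy $X_i=x_i$ for $i<n$. If it were trivial, \eqref{triv} would give $a_{ij}=\delta_{ij}$ for $i,j<n$. This is false, since $S\partial_n\varphi\neq0$. \qed

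\medskip
\textbf{Proof of Corollary \ref{c1}.} The symmetric matrices that annihilate a given $\xi$ form a space of dimension at least $n(n-1)/2$. The codimension of $V_\Theta$ is at most $N-1$, where $N$ is the number of lines $\R\omega$ with $\omega\in\Theta$. So \eqref{R} requires $N\geq n(n-1)/2+1$.

For the converse statements we take $\xi\in\Theta$. If $T\in V_\Theta$ and $T\xi=0$, then $T$ induces a quadratic form on $\R^n/\R\xi$ that vanishes on the image of $\Theta$. Thus \eqref{R} holds as soon as no non-zero quadratic form vanishes on this image. This is the case for $\xi=e_n$ and
$$\Theta=\{e_1,\dots,e_n\}\cup\{(e_i+e_j)/\sqrt2:\ 1\leq i<j\leq n-1\},$$
which has $n(n-1)/2+1$ elements. It is also the case for $n=2$ and two non-parallel directions.

Let $n=3$, and consider four pairwise non-parallel directions that are not coplanar. If three of them are coplanar, let $\xi$ be the fourth. Otherwise let $\xi$ be any of them. The other three have non-zero, pairwise non-parallel images in the plane $\R^3/\R\xi$, so \eqref{R} holds. Conversely, \eqref{R} implies $N\geq4$, and we saw in Section \ref{s5} that it implies that $\Theta$ spans $\R^3$. A basis contained in $\Theta$, together with one further line, gives the four directions. \qed

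\medskip
\textbf{Proof of Corollary \ref{c2}.} If $a=I$, the function $h$ of Proposition \ref{p1} is $\omega\cdot x$, and \eqref{eik} gives $\rho=1$.

In the second case the medium is trivial by Theorem \ref{t1}, and \eqref{triv} gives $DX\,DX^T=(\rho/\sigma)I$ with $\det DX>0$. So $X$ is a $1$-quasiconformal homeomorphism of $\R^n$. Such a map is holomorphic if $n=2$ and a M\"obius transformation if $n\geq3$ (see e.g. \cite{IM}). Being the identity outside $B$, it is the identity everywhere. Hence $\rho=\sigma=1$. \qed

\section{Connection with non-scattering wave numbers}\label{s7}

For $k>0$, a scattering solution is a solution $u=e^{ik\omega\cdot x}+u^s\in H^1_{loc}(\R^n)$ of \eqref{eq}, with $p=ik$, such that $u^s$ satisfies the Sommerfeld radiation condition. Its far field pattern is defined by
$$u^s(r\theta)=r^{-\frac{n-1}2}e^{ikr}\big(u^\infty(\theta)+O(r^{-1})\big),\qquad r\to\infty.$$
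The wave number $k$ is called non-scattering if $u^\infty=0$. Discreteness of such wave numbers is usually deduced from that of the transmission eigenvalues, which is known under sign conditions on the contrast near the boundary of its support (see the survey \cite{CV}). Results for prescribed incident waves, under assumptions on the contrast or on the geometry, are given in \cite{BCN,VX,Xi}. For plane waves we need no such assumption.

Let $F(\omega)$ be the set of $k>0$ for which some scattering solution has vanishing forward amplitude, $u^\infty(\omega)=0$. It contains all non-scattering wave numbers for the direction $\omega$.

\begin{Thm}\label{t3}
Let the medium be non-trivial and let $\Theta$ satisfy \eqref{R}. Then for at least one $\omega\in\Theta$, the set $F(\omega)$ meets every bounded interval in a finite set. For a medium of the form \eqref{metric}, the same holds for the sets $\Theta$ in (a), (b) and (c) of Theorem \ref{t2}. If $a=I$ and $\rho\not\equiv1$, it holds for every $\omega\in\Sp$.
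\end{Thm}

\begin{proof}
The coefficients are real, so the flux $\operatorname{Im}\int\overline u\,\partial_ru\,dS$ through any large sphere is zero. This gives the optical theorem
$$\|u^\infty\|^2_{L^2(\Sp)}=-2\Big(\frac{2\pi}k\Big)^{\frac{n-1}2}\operatorname{Re}\big(e^{i\pi(n-1)/4}u^\infty(\omega)\big).$$
If $k\in F(\omega)$, we get $u^\infty=0$. Rellich's lemma (see e.g. \cite{CK}) then shows that $u^s=0$ outside $B$. Thus $iF(\omega)\subset Z(\omega)$. If $F(\omega)$ has infinitely many points in a bounded interval, the medium is therefore invisible in the direction $\omega$. The three assertions now follow from Theorem \ref{t1}, Theorem \ref{t2} and Corollary \ref{c2}.
\end{proof}

\begin{rem}
Invisibility can also be read from one pulse. Let $\psi\in C^\infty_0(\R)$ be non-zero, and let $U$ be the solution of \eqref{wave} that equals $\psi(t-\omega\cdot x)$ for $t\ll0$. Suppose that $U=\psi(t-\omega\cdot x)$ on $\R\times\partial B$. By uniqueness for the exterior Dirichlet problem, this equality holds everywhere outside $B$. For large real $p$, the Laplace transform $\int_\R e^{-pt}U\,dt$ then solves \eqref{eq} and equals $\hat\psi(p)e^{-p\,\omega\cdot x}$ outside $B$, where $\hat\psi$ is the Laplace transform of $\psi$. So $-p\in Z(\omega)$ whenever $\hat\psi(p)\neq0$, and the medium is invisible in the direction $\omega$.
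\end{rem}

\section{Appendix}

In dimension three, harmonic coordinates need not be injective, and their Jacobian can change sign \cite{BMN}. We show here that this cannot happen when they carry $\rho\,dx$ to the Lebesgue measure.

We use the theorem of \v Cernavski\u\i{} and V\"ais\"al\"a in the following form (see \cite{Va} and \cite[Chapter I, Section 4]{Ri}). Let $X:\R^n\to\R^n$ be continuous and open, with discrete fibers. Then its local topological index is either positive at every point or negative at every point.

\begin{Thm}\label{tA}
Let $(a,\rho)$ be a medium. Let $X:\R^n\to\R^n$ be a Lipschitz map, equal to the identity outside $B$, with $\A X_j=0$ in $\R^n$ for all $j$. Assume that
\begin{equation}\label{mp}
\int_{X^{-1}(E)}\rho\,dx=|E|\quad\text{for every bounded Borel set }E.
\end{equation}
Then $X$ is a bi-Lipschitz homeomorphism of $\R^n$ and $\det DX=\rho$ a.e.
\end{Thm}

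\begin{proof}
Let $L$ be the Lipschitz constant of $X$, and put $J=\det DX$ and $G=DX\,a\,DX^T$. We write $B(x,r)$ for the open ball of center $x$ and radius $r$.

\textbf{Step 1: non-degeneracy.} For a closed ball $K$, \eqref{mp} and the area formula give
$$\int_K\rho\,dx\leq\int_{X^{-1}(X(K))}\rho\,dx=|X(K)|\leq\int_K|J|\,dx.$$
Hence $|J|\geq\rho\geq b$ a.e. As $DX$ is bounded, there is $\gamma>0$ with $\gamma I\leq G\leq\gamma^{-1}I$ a.e.

\textbf{Step 2: the fibers are finite.} Suppose that $x_1,\dots,x_N$ are distinct points with the same image $y$. For small $r$ the balls $B(x_i,r)$ are disjoint, and $X$ maps them into $B(y,Lr)$. By \eqref{mp}, $Nb\leq L^n$.

\textbf{Step 3: $X$ is open.} Fix $x_0$ and let $y_0=X(x_0)$. By Step 2, for every sufficiently small ball $W$ centered at $x_0$, the distance $d$ from $y_0$ to $X(\partial W)$ is positive. We claim that $B(y_0,d/2)\subset X(\overline W)$.

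Suppose instead that some $y\in B(y_0,d/2)$ is not in $X(\overline W)$. Choose $\beta>0$ with $(\beta+2)\gamma\geq n\gamma^{-1}$. The function $v=|X-y|^{-\beta}$ is Lipschitz on $\overline W$. With $e=(X-y)/|X-y|$, the chain rule \eqref{chain} gives
$$\A v=-\beta|X-y|^{-\beta-2}\big((\beta+2)Ge\cdot e-\tr G\big)\leq0\quad\text{in }W.$$
By the weak maximum principle, $v(x_0)\leq\max_{\partial W}v$. This is impossible, because $|y_0-y|<d/2$ while $|X-y|>d/2$ on $\partial W$. The claim follows. Since $W$ is arbitrarily small, $X$ is open.

\textbf{Step 4: $X$ is a homeomorphism.} By Steps 2 and 3 the theorem quoted above applies. The local index equals $1$ outside $\overline B$, so it is positive everywhere. On a large ball, $X$ has the boundary values of the identity, and so its degree at any $y$ in that ball is $1$. This degree is the sum of the local indices over the fiber of $y$. Hence every fiber consists of exactly one point, and the open map $X$ is a homeomorphism.

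At a point of differentiability where $J\neq0$, the local index is the sign of $J$. Thus $J>0$ a.e. The area formula and \eqref{mp} now give
$$\int_KJ\,dx=|X(K)|=\int_K\rho\,dx$$
for every closed ball $K$, so $J=\rho$ a.e.

\textbf{Step 5: the inverse is Lipschitz.} Let $x\neq x'$ and $r=|X(x)-X(x')|$. The preimage of the segment $[X(x),X(x')]$ is a curve joining $x$ to $x'$. For each integer $j\geq0$ with $2jr\leq|x-x'|$, choose a point $x_j$ on this curve with $|x_j-x|=2jr$. The number $N$ of these points satisfies $2Nr>|x-x'|$. The balls $B(x_j,r)$ are disjoint, and $X$ maps them into $B(X(x),(L+1)r)$. By \eqref{mp}, $Nb\leq(L+1)^n$. Therefore
$$|x-x'|\leq2b^{-1}(L+1)^n\,|X(x)-X(x')|.\qedhere$$
\end{proof}

\end{document}
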